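# The Capacity Region of the Two-Receiver Gaussian Broadcast Channel with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the capacity region of the scalar two-receiver Gaussian broadcast channel with noiseless feedback. The result covers common and private messages, every power and every noise covariance. In particular, the 1984 outer bound of Ozarow and Leung is tight. The code aims a linear feedback loop at a virtual receiver that sees both outputs, which leaves the two real receivers with additive shares of the modulo sum of their messages. As consequences, multiple-access/broadcast duality fails for feedback capacity, and feedback lowers the minimum energy per bit. We also show that, with independent noises of equal variance, linear-feedback coding is strictly suboptimal for every number of receivers $K\ge2$ and every power.

## 1. The problem and previous results

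The channel is
$$Y_{k,t}=X_t+Z_{k,t},\qquad k=1,2.$$
The noise pairs are i.i.d. centered Gaussian, with variances $N_1,N_2>0$ and correlation coefficient $\rho\in[-1,1]$. The messages $M_0,M_1,M_2$ are independent and uniform, with rates $R_0,R_1,R_2$. Receiver $k$ must decode $(M_0,M_k)$ from its own outputs. The input $X_t$ is a function of the messages and all past outputs, subject to $\frac1n\sum_t\mathbb E X_t^2\le P$, where $P>0$. The capacity region is the closure of the set of rates achievable with vanishing average error probability. Logarithms are natural.

The best previous results are as follows.

* **Degraded channels.** El Gamal [3] showed that feedback does not help a physically degraded channel.
* **Outer bound.** Ozarow and Leung [2] showed that feedback can help otherwise. They obtained an outer bound by giving both outputs to one receiver.
* **Linear codes.** The code of [2] was extended or improved by Kramer [4], by Elia [5], and by the LQG code of Ardestanizadeh, Minero and Franceschetti [6]. For independent noises, Belhadj Amor, Steinberg and Wigger [7] found the region achievable by all linear-feedback codes. It equals the feedback capacity region of the dual multiple-access channel under a sum-power constraint.
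* **Nonlinear codes.** Such codes appear in [8–10]. As reported in [7], the linear codes outperform them on this channel.
* **High SNR.** Gastpar, Lapidoth, Steinberg and Wigger [1] used successive noise cancellation to find the asymptotics of the private-message sum capacity as $P\to\infty$.

The capacity region at finite power has remained open. Even for independent noises of equal variance, [6] and [7] leave open whether the LQG code achieves the sum capacity.

For comparisons only, we use the following result of [6, 7]. With $K$ receivers and independent unit-variance noises, the LQG code attains the linear-feedback sum capacity $C_{\rm lin}=\frac12\log(1+P\phi)$. Here $\phi\in[1,K]$ solves $(1+P\phi)^{K-1}=(1+P\phi(K-\phi)/K)^K$. Substituting $b^K=1+P\phi$ gives
$$C_{\rm lin}=\frac K2\log b,\qquad P=\frac{(b^K-1)^2}{Kb^{K-1}(b-1)}.\tag{1}$$

## 2. New results

Let
$$N_0=\min_{\lambda\in\mathbb R}\operatorname{Var}\big(\lambda Z_1+(1-\lambda)Z_2\big)$$
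be the noise variance of a receiver that sees both outputs. For independent noises, $N_0=N_1N_2/(N_1+N_2)$.

**Theorem 1.** The feedback capacity region is the set of nonnegative triples $R=(R_0,R_1,R_2)$ with $\Pi(R)\le P$, where
$$\boxed{\;\Pi(R)=N_0\big(e^{2(R_0+R_1+R_2)}-1\big)+\max_{k=1,2}\,(N_k-N_0)\big(e^{2(R_0+R_k)}-1\big).\;}$$

For $R_0=0$ this is the Ozarow–Leung outer bound. The new part is achievability.

If $|\rho|=1$ and the noises are not identical, then $N_0=0$. In that case both receivers attain their single-user capacities simultaneously, at every power.

**Corollary 2.** For independent unit-variance noises, the private-message sum capacity is
$$C_\Sigma(P)=\log\frac{\sqrt{9+8P}-1}{2}.$$
For every $P>0$ it strictly exceeds $C_{\rm lin}$, and hence the feedback sum capacity of the dual multiple-access channel. The minimum energy per bit is exactly $3/4$ of its value without feedback or with linear feedback: $-2.84$ dB in place of $-1.59$ dB.

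For example, at $P=2$ the sum capacity is exactly 1 bit per channel use. Linear feedback gives 0.928 bit, and no feedback gives 0.792 bit.

**Theorem 3.** Consider $K\ge2$ receivers with independent unit-variance noises, and any $P>0$. With $b>1$ as in (1), the feedback sum capacity is at least
$$C_{\rm lin}-\frac12\log\left(1-\frac{b(1-b^{-K})^2}{K^2(1+P)^2}\right)>C_{\rm lin}.$$

This answers the question of [6] in the negative for all $K\ge2$ and $P>0$.

### The idea

In a cancellation loop, as in the successive noise cancellation of [1], the transmitter sends a message point once and afterwards sends only past noise. A geometrically weighted sum of the outputs then reveals the point with exponential precision.

We apply such a loop to a linear combination of $Y_1$ and $Y_2$, which neither receiver observes. The message point encodes $A_1+A_2\bmod L$, where receiver $k$ wants $A_k$. The weighted sum splits into two terms, one computable at each receiver. After rounding, and ignoring a carry, the receivers hold integers $W_1,W_2$ with
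$$W_1+W_2\equiv A_1+A_2\pmod L.$$
The single common symbol $U\equiv A_1-W_1\equiv W_2-A_2$ now lets both decode.

For independent unit-variance noises, cancellation with power $S$ produces shares at rate $\frac12\log(1+2S)$. A superimposed common code delivers $U$ at rate $\frac12\log\frac{1+P}{1+S}$. Equating the two rates gives Corollary 2.

Unequal variances need two further ingredients. One is a second cancellation loop for the stronger receiver. The other is a way to carry common information by rotating the feedback signal, at no cost in power.

The cancellation loops descend from Schalkwijk and Kailath [11], and we write them in the state form of [5, 6]. Sending, in a later block, one message that helps both receivers goes back to Dueck [12]; see also [8, 9]. Coding across interleaved copies of a linear scheme also appears in [13].

## 3. Noise decomposition and converse

Suppose the noises are not identical. Let $V$ be $Z_1-Z_2$ scaled to unit variance, and put $c_k=\mathbb E[Z_kV]$. Then $Z_0=Z_k-c_kV$ is the same for both $k$ and is independent of $V$. Thus
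$$Z_k=Z_0+c_kV,\qquad Z_0=\lambda_1Z_1+\lambda_2Z_2,\qquad \lambda_1+\lambda_2=1\tag{2}$$
for suitable $\lambda_1,\lambda_2$. Moreover, $\operatorname{Var}Z_0=N_0$ and $c_k^2=N_k-N_0$. If $Z_1=Z_2$ almost surely, take $Z_0=Z_1$, $V=0$, $c_1=c_2=0$ and $(\lambda_1,\lambda_2)=(1,0)$.

We include the converse for completeness. It is the argument of [2, 3].

**Converse.** Put $Y_{0,t}=X_t+Z_{0,t}$ and $T_t=(M_0,M_2,Y_1^{t-1},Y_2^{t-1})$. Fano's inequality, the Gaussian entropy bound and conditioning give
$$R_0+R_2\le\tfrac12\log\big(2\pi e(P+N_2)\big)-\frac1n\sum_th(Y_{2,t}\mid T_t)+o(1).\tag{3}$$

Assume first that $N_0>0$. The pairs $(Y_{1,t},Y_{2,t})$ and $(Y_{0,t},V_t)$ determine each other, and $V_t$ is independent of $(M_1,T_t,Y_{0,t})$. Therefore
$$R_1\le\tfrac1n I(M_1;Y_1^n,Y_2^n\mid M_0,M_2)+o(1)=\frac1n\sum_th(Y_{0,t}\mid T_t)-\tfrac12\log(2\pi eN_0)+o(1).$$
The conditional entropy power inequality gives
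$$h(Y_{2,t}\mid T_t)\ge\psi\big(h(Y_{0,t}\mid T_t)\big),\qquad \psi(x)=\tfrac12\log(e^{2x}+2\pi ec_2^2).$$
The function $\psi$ is increasing and convex. Jensen's inequality and (3) therefore yield
$$P+N_2\ge e^{2(R_0+R_2)}\big(N_0e^{2R_1}+c_2^2\big).\tag{4}$$

If $N_0=0$, then (4) follows from (3) and $h(Y_{2,t}\mid T_t)\ge h(Z_{2,t})$. Inequality (4) and its mirror image together say that $\Pi(R)\le P$. ∎

## 4. Two tools

Write $D$ for the unit delay. For a causal stable filter $G=\sum_{j\ge0}g_jD^j$, put $\|G\|^2=\sum_j|g_j|^2$. We call $G$ *monic* if $g_0=1$. In that case $\|G-1\|^2=\|G\|^2-1$.

### 4.1 Cancellation loops

Let $\gamma>1$ and $|p|<1$. The *$(\gamma,p)$-loop* driven by a sequence $w_t$ has state $\sigma_t$, signal $e_t$ and output $o_t$, defined by
$$\sigma_{t+1}=p\sigma_t+w_t,\qquad e_t=-(\gamma-p)\sigma_t,\qquad o_t=e_t+w_t.$$
It follows that $\sigma_{t+1}=\gamma\sigma_t+o_t$. Telescoping gives
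$$-\sum_{t=1}^n\gamma^{-t}o_t=\sigma_1-\gamma^{-n}\sigma_{n+1}.\tag{5}$$
For $p=0$ the signal is a multiple of the preceding noise sample, as in [1].

The transfer function from $w$ to $o$ is
$$H_{\gamma,p}=\frac{1-\gamma D}{1-pD},\qquad \|H_{\gamma,p}\|^2=1+\frac{(\gamma-p)^2}{1-p^2}.\tag{6}$$
On the unit circle $|H_{\gamma,1/\gamma}|=\gamma$. By Parseval's identity,
$$\|H_{\gamma,1/\gamma}\,G\|=\gamma\|G\|\quad\text{for every }G.\tag{7}$$

### 4.2 A common message carried by rotations

A *row scheme* is a fixed, stable, finite-dimensional, time-invariant linear system. It computes an input $x_t$ from its initial state and the noises before time $t$. Its outputs are $y_{k,t}=x_t+z_{k,t}$. We run it for $n$ steps from an initial state of norm $O(1/n)$.

Given the initial state, any causal stable filtering of $x$ or $y_k$ is Gaussian, with mean $O(1/n)$ uniformly in $t$. Its variance is a partial sum of a convergent series of nonnegative terms. The variance is therefore at most its limit, which we call the *stationary variance*.

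For Theorem 3 we also allow complex row schemes with circular noise. One complex symbol then takes two channel uses, and variances are per real dimension. Put $m=n$ in the real case and $m=2n$ in the complex case. The next lemma holds for any fixed number of receivers.

**Lemma 4.** Suppose that $x$ has stationary variance at most $Q<P$. For each $k$, let $F_k$ be a monic causal stable filter, and let $E_k$ be the stationary variance of $F_ky_k$. Let
$$0<R_c<\min_k\frac12\log\frac{Q+N_k}{E_k}.$$
Then, for large $n$, there is a random code of length $mn$ that runs $n$ copies ("rows") of the scheme for $n$ steps and also carries an index $u$ from a set of size at most $e^{mnR_c}$. It has the following properties, uniformly in $u$ and the initial states.

1. For every realization of the code, the rows evolve as independent copies of the scheme, the transmitter knows all their signals, and the average power is at most $P$.
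2. With probability $1-e^{-\Omega(n)}$ over the code and the noise, each receiver $k$ recovers $u$ and its outputs $y_{k,t}$ in all rows.

**Proof.** *Encoding.* Draw independent Haar orthogonal $m\times m$ matrices $O_t(u)$, one for each step and each index. Let $\mathbf x_t\in\mathbb R^m$ collect the step-$t$ inputs of the rows. Put $q_t=\sqrt{Q-\operatorname{Var}x_t}$, where the variance is conditional on the initial state and does not depend on it. In step $t$, use the channel $m$ times to send
$$\mathbf X_t=O_t(u)(\mathbf x_t+q_t\mathbf 1).$$
The transmitter learns the channel noises $\mathbf Z_{k,t}$ through feedback, and drives the rows with $\mathbf z_{k,t}=O_t(u)^{\mathsf T}\mathbf Z_{k,t}$. These vectors have the same joint law as the channel noises. Also $\mathbb E\|\mathbf X_t\|^2=m(Q+O(1/n))$. This proves property 1.

*Decoding.* Fix a small $\varepsilon>0$. For each candidate $u'$, receiver $k$ forms
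$$\hat{\mathbf y}_t=O_t(u')^{\mathsf T}\mathbf Y_{k,t}-q_t\mathbf 1.$$
It accepts $u'$ if $\|(F_k\hat{\mathbf y})_t\|^2\le m(E_k+\varepsilon)$ for all $t\le n$.

For $u'=u$ we have $\hat{\mathbf y}_t=\mathbf y_{k,t}$. Gaussian concentration and a union bound over $t$ show that, with probability $1-e^{-\Omega(n)}$, the true index is accepted and
$$\|\mathbf Y_{k,t}\|^2=\|\mathbf y_{k,t}+q_t\mathbf 1\|^2\ge m(Q+N_k-\varepsilon)\quad\text{for all }t.\tag{8}$$

*A cap bound.* A uniform point on the unit sphere of $\mathbb R^m$ lies in a given ball of radius $\delta<1$ with probability at most $\delta^{m-1}$. Indeed, the intersection lies in a cap of angular radius $\arcsin\delta$. The measure of that cap relative to a hemisphere is
$$\frac{\int_0^\delta s^{m-2}(1-s^2)^{-1/2}\,ds}{\int_0^1s^{m-2}(1-s^2)^{-1/2}\,ds}\le\delta^{m-1},$$
as the substitution $s=\delta s'$ shows.

*False indices.* Fix $u'\ne u$, and condition on received vectors that satisfy (8). The vectors $O_t(u')^{\mathsf T}\mathbf Y_{k,t}$ are then independent and uniform on their spheres. Since $F_k$ is monic and causal, given the earlier vectors, the test at step $t$ confines the current vector to a ball of radius $\sqrt{m(E_k+\varepsilon)}$. Hence some false index is accepted with probability at most
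$$e^{mnR_c}\left(\frac{E_k+\varepsilon}{Q+N_k-\varepsilon}\right)^{n(m-1)/2}.$$
For small enough $\varepsilon$ this is $e^{-\Omega(n^2)}$. ∎

## 5. Achievability in Theorem 1

Assume without loss of generality that $N_1\le N_2$, so that $|c_1|\le|c_2|$.

The function $\Pi$ is continuous and convex, and $\Pi(0)=0$. Hence the triples with positive coordinates and $\Pi(R)<P$ are dense in the claimed region. Fix such a triple and put
$$Q=\Pi(R),\qquad B=e^{2(R_0+R_1+R_2)},\qquad B_k=e^{2(R_0+R_k)},\qquad \Delta=\max_kc_k^2(B_k-1).$$
Then
$$Q=N_0(B-1)+\Delta,\qquad Q+N_k=N_0B+c_k^2+\Delta.\tag{9}$$

### 5.1 The row scheme

Decompose the row noises as $z_k=z_0+c_kv$, following (2). The input is $x=s+r$, where $s$ and $r$ are the signals of two loops.

* **Sharing loop.** Let $\alpha=e^{\min(R_1,R_2)}$. Then $s$ is the signal of the $(\alpha,1/\alpha)$-loop driven by $z_0$. Denote its state by $\sigma$. Its output is
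$$s+z_0=\lambda_1y_1+\lambda_2y_2-r.\tag{10}$$
* **Private loop.** If $R_1\le R_2$, put $r=0$. Otherwise let $a=e^{R_1-R_2}$, and let $r$ be the signal of the $(a,p)$-loop driven by $s+z_1$, with $p$ chosen below. Denote its state by $\sigma'$. Its output is $r+s+z_1=y_1$.

The system is triangular, with eigenvalues $1/\alpha$ and, when the private loop is present, $p$. It is therefore stable.

**Lemma 5.** One can choose $p\in(-1,1)$ and a monic causal stable filter $F$ such that $x$ has stationary variance at most $Q$, and the stationary variances $E_k$ of $Fy_k$ satisfy
$$B_2E_k\le Q+N_k,\qquad k=1,2.\tag{11}$$

**Proof.** We work with transfer functions from the independent white noises $z_0$ and $v$. Write $H_0=H_{\alpha,1/\alpha}$.

**Case $R_1\le R_2$.** Take $F=1$. Here $\alpha^2B_2=B$, and
$$x=(H_0-1)z_0,\qquad y_k=H_0z_0+c_kv.$$
So $x$ has stationary variance $N_0(\alpha^2-1)\le Q$, and $E_k=\alpha^2N_0+c_k^2$. Since $c_k^2(B_2-1)\le c_2^2(B_2-1)\le\Delta$, inequality (11) follows from (9).

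**Case $R_1>R_2$.** Here $B_1=a^2B_2$ and $\alpha^2B_1=B$. Define
$$\tau_*=\sqrt{\frac{B_2-1}{B_1-1}},\qquad\text{so that}\qquad 1-a^2\tau_*^2=\frac{a^2-1}{B_1-1}>0.$$
For $\tau\in[-\tau_*,\tau_*]$, put
$$p=\frac{a^{-1}+a\tau}{1+\tau},\qquad H_1=H_{a,p},\qquad F=\frac{1-pD}{1-D/a}.$$
Direct computation gives
$$a-p=\frac{a^2-1}{a(1+\tau)},\qquad p-\frac1a=\tau(a-p),\qquad 1-p^2=\frac{(a^2-1)(1-a^2\tau^2)}{a^2(1+\tau)^2}.\tag{12}$$
In particular $|p|<1$. By (6),
$$\|H_1\|^2=1+\frac{a^2-1}{1-a^2\tau^2}\le B_1.$$

*Power.* We have $y_1=H_1(H_0z_0+c_1v)$, and so
$$x=(H_1H_0-1)z_0+c_1(H_1-1)v.$$
By (7), its stationary variance is
$$N_0(\alpha^2\|H_1\|^2-1)+c_1^2(\|H_1\|^2-1)\le N_0(B-1)+c_1^2(B_1-1)\le Q.$$

*Receiver 1.* Since $FH_1=H_{a,1/a}$, equation (7) gives $E_1=a^2(\alpha^2N_0+c_1^2)$. Thus
$$B_2E_1=N_0B+c_1^2B_1\le Q+N_1.$$

*Receiver 2.* We have $y_2=H_1H_0z_0+\big(c_2+c_1(H_1-1)\big)v$. By (12),
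$$F\cdot\big(c_2+c_1(H_1-1)\big)=\frac{c_2(1-pD)-c_1(a-p)D}{1-D/a}=c_2-\frac{(a-p)(c_1+c_2\tau)D}{1-D/a}.$$
Therefore
$$E_2=a^2\alpha^2N_0+c_2^2+(a^2-1)\frac{(c_1+c_2\tau)^2}{(1+\tau)^2}.$$
Now
$$B_2(a^2-1)=(B_1-1)(1-\tau_*^2),\qquad \Delta-c_2^2(B_2-1)=(B_1-1)\max\{0,\,c_1^2-c_2^2\tau_*^2\}.$$
By (9), inequality (11) for $k=2$ is therefore equivalent to
$$(1-\tau_*^2)\frac{(c_1+c_2\tau)^2}{(1+\tau)^2}\le\max\{0,\,c_1^2-c_2^2\tau_*^2\}.\tag{13}$$

*Choice of $\tau$.* If $|c_1|\le\tau_*|c_2|$, choose $\tau\in[-\tau_*,\tau_*]$ with $c_1+c_2\tau=0$. Then (13) holds.

Otherwise $c_1\ne0$, and $w=\tau_*|c_2/c_1|$ lies in $[\tau_*,1)$. Choose $\tau=\pm\tau_*$ with $c_2\tau=-wc_1$. Since $\tau\ge-w$, the left side of (13) equals
$$c_1^2(1-w)^2\,\frac{1-\tau}{1+\tau}\le c_1^2(1-w)^2\,\frac{1+w}{1-w}=c_1^2-c_2^2\tau_*^2.$$
So (13) holds in this case too. ∎

By Lemmas 4 and 5, a *frame* of $n^2$ channel uses can run $n$ rows of this scheme and carry a common index at any rate below $\frac12\log B_2=R_0+R_2$.

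### 5.2 The messages in one row

Fix $\eta\in(0,1)$ and put $L=\lceil\alpha^{(1-\eta)n}\rceil$. Each row carries symbols $A_1,A_2\in\{0,\dots,L-1\}$, where $A_k$ is part of $M_k$. Set
$$J=(A_1+A_2)\bmod L,\qquad \sigma_1=\frac{J}{nL}.$$
If $R_1>R_2$, also put $L'=\lceil a^{(1-\eta)n}\rceil$. The row then carries a further part $A'\in\{0,\dots,L'-1\}$ of $M_1$, through $\sigma'_1=A'/(nL')$.

Call the row *good* if
$$|nL\alpha^{-n}\sigma_{n+1}|<1\qquad\text{and}\qquad |nL'a^{-n}\sigma'_{n+1}|<\tfrac12,$$
where the second condition applies only when the private loop is present. The states have bounded second moments, and both coefficients decay exponentially. By Chebyshev's inequality, a row is good with probability $1-e^{-\Omega(n)}$.

Suppose that the row is good and that each receiver knows its own row outputs.

**The private symbol.** When the private loop is present, (5) gives
$$-nL'\sum_ta^{-t}y_{1,t}=A'-nL'a^{-n}\sigma'_{n+1}.$$
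Receiver 1 rounds this to obtain $A'$. It then reconstructs every $r_t$ exactly, using $\sigma'_{t+1}=a\sigma'_t+y_{1,t}$. So receiver 1 knows $r$ whether or not the loop is present.

**The shares.** Receivers 1 and 2 compute, respectively,
$$G_1=-nL\sum_t\alpha^{-t}(\lambda_1y_{1,t}-r_t),\qquad G_2=-nL\sum_t\alpha^{-t}\lambda_2y_{2,t},$$
and put $W_k=\lfloor G_k\rfloor$. By (5) and (10),
$$G_1+G_2=J-nL\alpha^{-n}\sigma_{n+1}.$$
The integer $J-W_1-W_2$ therefore lies strictly between $-1$ and $3$.

**The common correction.** The transmitter knows $W_1$ and $W_2$. In every row, good or not, it forms
$$U=(A_1-W_1)\bmod L,\qquad C=(J-W_1-W_2)\bmod 3.$$
In a good row $J=W_1+W_2+C$, and hence
$$A_1\equiv W_1+U,\qquad A_2\equiv W_2+C-U\pmod L.\tag{14}$$
Thus the pair $(U,C)$, which takes only $3L$ values, lets both receivers decode.

### 5.3 The complete code

Use $n+1$ frames with independent rotation codes. The first $n$ frames carry fresh messages, and the last carries fixed dummy messages. The common index of each frame consists of:

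* the $n$ pairs $(U,C)$ from the preceding frame, with fixed values in the first frame;
* a part of $M_0$ taking $\lceil e^{n^2(1-\eta)R_0}\rceil$ values;
* if $R_2>R_1$, a further part of $M_2$ taking $\lceil e^{n^2(1-\eta)(R_2-R_1)}\rceil$ values.

In both cases the logarithm of the number of indices is
$$n^2(1-\eta)(R_0+R_2)+O(n).$$
So for large $n$, Lemma 4 applies with $R_c=(1-\eta/2)(R_0+R_2)$.

The index and initial states of a frame depend only on the messages and on earlier frames. They are independent of that frame's noise and rotations, so we may condition on them. A union bound over the $n+1$ frames and $n^2$ data rows shows that, with probability tending to one, all indices and row outputs are recovered and all data rows are good. On this event, Section 5.2 shows that both receivers decode correctly.

The power constraint holds for every realization of the rotations. We may therefore fix a realization whose error probability is at most the average.

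Each data frame carries at least $n^2(1-\eta)R_i$ nats of $M_i$, for $i=0,1,2$. The rates are thus at least $\frac n{n+1}(1-\eta)R_i$. Consecutive blocklengths $(n+1)n^2$ have ratio tending to one, so padding with zeros handles all other blocklengths. Letting $n\to\infty$ and then $\eta\to0$ proves Theorem 1. ∎

## 6. Proofs of the remaining results

### Proof of Corollary 2

Here $N_0=N_k-N_0=\frac12$. For a fixed sum rate $R_1+R_2=\log b$, the function $\Pi$ is smallest at $R_1=R_2$. The least power needed is therefore
$$P_*(b)=\frac{b^2+b-2}{2}.$$
Solving for $b$ gives $C_\Sigma$. By (1) with $K=2$, linear feedback needs the strictly larger power
$$P_{\rm lin}(b)=\frac{b^2+b-1-b^{-1}}2=P_*(b)+\frac{1-b^{-1}}2.$$

For $b>1$ we have $b-1\ge\log b$, $\;b^2-1\ge2\log b$ and $b-b^{-1}\ge2\log b$. In each inequality the ratio of the two sides tends to one as $b\downarrow1$. Hence
$$\inf_{b>1}\frac{P_*(b)}{\log b}=\frac32,\qquad \inf_{b>1}\frac{P_{\rm lin}(b)}{\log b}=2.$$
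Without feedback the sum capacity is $\frac12\log(1+P)$, and the minimum energy per nat is also 2. ∎

### Proof of Theorem 3

We use the LQG code of [6] as a complex row scheme. Put $a=\sqrt b$, $\omega=e^{2\pi i/K}$ and $\kappa=a-a^{1-2K}$. For $k=1,\dots,K$ and $j\in\mathbb Z_K$, define
$$\sigma_{k,t+1}=a\omega^k\sigma_{k,t}+y_{k,t},\qquad \xi_{j,t}=\frac1K\sum_k\omega^{jk}\sigma_{k,t},\qquad x_t=-\kappa\,\xi_{1,t}.$$
The variables $\zeta_{j,t}=K^{-1}\sum_k\omega^{jk}z_{k,t}$ are independent, with variance $1/K$ per real dimension. They drive the recursion
$$\xi_{j,t+1}=a\,\xi_{j+1,t}+\zeta_{j,t}\quad(j\ne0),\qquad \xi_{0,t+1}=a^{1-2K}\xi_{1,t}+\zeta_{0,t}.$$
The $K$-th power of its transition matrix is $a^{-K}I$, so the system is stable. In stationarity,
$$\xi_{1,t}=a^{-K}\xi_{1,t-K}+\sum_{j=1}^Ka^{j-1}\zeta_{j,t-j}.\tag{15}$$
Thus $x$ has stationary variance $\kappa^2b^K/(K(b-1))$, which equals $P$ by (1).

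By (15), $x_t$ involves only those $\zeta_{j,s}$ with $j\equiv t-s\pmod K$. Since $K\ge2$, the variables $x_t$ and $x_{t-1}$ are independent. The coefficient of $z_{k,t-1}$ in $x_t$ is $-\kappa\omega^k/K$. Hence $y_k$ has stationary variance $1+P$ and lag-one correlation coefficient
$$\mu_k=-\frac{\kappa\,\omega^k}{K(1+P)}.$$
The filter $F_k=1-\mu_kD$ then gives $E_k=(1+P)(1-|\mu_k|^2)$. At any power larger than $P$, Lemma 4 with $Q=P$ carries a common index at every rate below $-\frac12\log(1-|\mu_k|^2)$. Use this index as extra private data for receiver 1.

The rows still carry their own messages. Encode a message for receiver $k$ by choosing $\sigma_{k,1}$ from an $L\times L$ square grid with a corner at the origin and spacing $1/(nL)$, where $L=\lceil a^{(1-\eta)n}\rceil$. Identity (5) holds with $\gamma=a\omega^k$ and $o=y_k$. By Chebyshev's inequality, receiver $k$ recovers the grid point with probability $1-e^{-\Omega(n)}$ in each row. This gives each receiver the rate $(1-\eta)\log a$ per real channel use.

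Fix the rotations as before and let $\eta\to0$. Since $\kappa^2=b(1-b^{-K})^2$, the stated sum rate is achievable at every power larger than $P$. Both that rate and the power in (1) are continuous in $b$, and the power, which equals $K^{-1}(b^K-1)\sum_{j=0}^{K-1}b^{-j}=K^{-1}\sum_{j=0}^{K-1}(b^{K-j}-b^{-j})$, is strictly increasing in $b$. Applying the result with $b'\uparrow b$ gives the claim at power $P$. ∎

Theorem 3 is only a lower bound. The capacity region for three or more receivers is not determined here.

## References

1. M. Gastpar, A. Lapidoth, Y. Steinberg and M. Wigger, "Coding schemes and asymptotic capacity of the Gaussian broadcast and interference channels with feedback," arXiv:1003.6082.
2. L. H. Ozarow and S. K. Leung-Yan-Cheong, "An achievable region and outer bound for the Gaussian broadcast channel with feedback," *IEEE Trans. Inf. Theory* 30 (1984).
3. A. El Gamal, "The capacity of the physically degraded Gaussian broadcast channel with feedback," *IEEE Trans. Inf. Theory* 27 (1981).
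4. G. Kramer, "Feedback strategies for white Gaussian interference networks," *IEEE Trans. Inf. Theory* 48 (2002).
5. N. Elia, "When Bode meets Shannon: control-oriented feedback communication schemes," *IEEE Trans. Autom. Control* 49 (2004).
6. E. Ardestanizadeh, P. Minero and M. Franceschetti, "LQG control approach to Gaussian broadcast channels with feedback," arXiv:1102.3214.
7. S. Belhadj Amor, Y. Steinberg and M. Wigger, "MIMO MAC-BC duality with linear-feedback coding schemes," arXiv:1404.2584.
8. O. Shayevitz and M. Wigger, "On the capacity of the discrete memoryless broadcast channel with feedback," *IEEE Trans. Inf. Theory* 59 (2013).
9. R. Venkataramanan and S. S. Pradhan, "An achievable rate region for the broadcast channel with feedback," *IEEE Trans. Inf. Theory* 59 (2013).
10. Y. Wu and M. Wigger, "Coding schemes with rate-limited feedback that improve over the nofeedback capacity for a large class of broadcast channels," arXiv:1401.6219.
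11. J. P. M. Schalkwijk and T. Kailath, "A coding scheme for additive noise channels with feedback, Part I," *IEEE Trans. Inf. Theory* 12 (1966).
12. G. Dueck, "Partial feedback for two-way and broadcast channels," *Information and Control* 46 (1980).
13. A. Ben-Yishai and O. Shayevitz, "The AWGN BC with MAC feedback: a reduction to noiseless feedback via interaction," arXiv:1503.05297.
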